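\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[The Stable Homology of the Moduli Spaces of Handlebodies]{The Stable Homology of the Moduli Spaces of Handlebodies Bounding Products of Spheres}
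\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $2\le p<q$ we identify the stable homology of the moduli spaces of the handlebodies $\natural^g(S^p\times D^{q+1})$ with the homology of $Q_0(BO(p+q+1)\langle p\rangle_+)$. We prove the corresponding statement for handles attached to an arbitrary compact manifold with boundary, with no assumption on its fundamental group. This takes the theorems of Galatius--Randal-Williams and Botvinnik--Perlmutter out of the middle dimension. As an application, pseudoisotopies of a $(p+q)$-manifold become trivial in the integral homology of its moduli space after stabilization by $S^p\times S^q$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of Main Results}
Perlmutter \cite{Per16} proved that the moduli spaces of highly connected manifolds satisfy homological stability under connected sum with $S^p\times S^q$ when $p<q<2p-2$. In \cite{Per18} he did the same for the handlebodies $S^p\times D^{q+1}$ which these products bound. Such theorems raise the question of what the stable homology is.

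An answer in the style of Madsen and Weiss \cite{MW} is known when the handles lie in the middle dimension. It is due to Galatius and Randal-Williams \cite{GRW14,GRW17} for $S^n\times S^n$, and to Botvinnik and Perlmutter \cite{BP} for $S^n\times D^{n+1}$ with $n\ge4$. Lobo Fernandes \cite{LF} extended the latter to a general class of $(2n+1)$-dimensional triads with $n\geq 3$. These proofs use parametrized surgery, in which surgery data are made disjoint by general position or a Whitney trick. Away from the middle dimension the data are too large for this. In this paper we answer the question for handlebodies of every index $p\ge2$ below the middle dimension, with no metastable restriction.

Throughout, $2\le p<q$, and we put $d=p+q$ and $m=d+1$. Let $M$ be a compact connected $d$-manifold with non-empty boundary. Forming boundary connected sums along $\partial M\times I$, put
$$N_g=(M\times I)\;\natural\;(S^p\times D^{q+1})^{\natural g}.$$
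The boundary of $N_g$ is the union of $M=M\times\{0\}$ and $M_g=M\#(S^p\times S^q)^{\#g}$. Let $\Diff(N_g,M)$ be the group of diffeomorphisms which fix a neighborhood of $M$. They may move $M_g$. Stacking $N_1$ below $N_g$ gives a stabilization map $\BDiff(N_g,M)\to\BDiff(N_{g+1},M)$, which covers the stabilization map $\BDiff^\partial(M_g)\to\BDiff^\partial(M_{g+1})$ of \cite{Per16}.

Let $M\to B_M\to BO(m)$ be the $p$th Moore--Postnikov factorization of the map classifying $TM\oplus\epsilon^1$. Write $Q=\Omega^\infty\Sigma^\infty$, and $Q_0$ for its basepoint component.

\begin{theorem}\label{thm:main}
Let $2\le p<q$, and let $M$ be a compact connected $(p+q)$-manifold with non-empty boundary. Then the scanning map
$$\hocolim_{g\to\infty}\BDiff(N_g,M)\longrightarrow Q_0\big((B_M)_+\big)$$
induces an isomorphism on integral homology.
\end{theorem}

For $M=D^d$ the space $B_M$ is the $p$-connected cover $BO(m)\langle p\rangle$, and we obtain:

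\begin{corollary}\label{cor:handlebody}
For all $2\le p<q$ there is an isomorphism
$$\varinjlim_g H_*\big(\BDiff((S^p\times D^{q+1})^{\natural g},D^{p+q});\Z\big)\;\cong\;H_*\big(Q_0(BO(p+q+1)\langle p\rangle_+);\Z\big).$$
In particular the stable rational cohomology is the polynomial algebra on the vector space $\widetilde H^*(BO(p+q+1)\langle p\rangle;\mathbb Q)$.
\end{corollary}

When $q<2p-2$, this and \cite{Per18} compute the homology for finite $g$ in a range of degrees.

Theorem \ref{thm:main} is a case of Theorem \ref{thm:theta}, which allows general tangential structures. In particular $B_M$ can be replaced by $M$ itself. Waldhausen obtained $Q(M_+)$ from such spaces of handlebodies in the limit where both $p$ and $q-p$ tend to infinity. That identification underlies the smooth stable parametrized $h$-cobordism theorem \cite{Wald,WJR}. Theorem \ref{thm:theta} shows that it holds in each fixed index and dimension, in all homological degrees.

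We also obtain a result about the moduli spaces of \cite{Per16} themselves. Let $C(M)$ be the group of pseudoisotopies of $M$.

\begin{theorem}\label{thm:pseudo}
For $p$, $q$ and $M$ as in Theorem \ref{thm:main}, the composite
$$BC(M)\longrightarrow\BDiff^\partial(M)\longrightarrow\hocolim_{g\to\infty}\BDiff^\partial\big(M\#(S^p\times S^q)^{\#g}\big)$$
is zero on reduced integral homology.
\end{theorem}

Under the hypotheses of \cite[Theorem 1.3]{Per16}, it follows that $BC(M)\to\BDiff^\partial(M)$ is already zero on reduced homology in the stable range of that theorem. The closest earlier result is due to Ebert \cite{Eb}. It concerns diffeomorphisms of a disk, for $q=p+1$, in rational homology and in the concordance stable range.

\begin{remark}
We do not determine the stable homology of $\BDiff^\partial(M_g)$ itself, where the boundary is not filled in. See \cite{HP,ER} for work on this when $q=p+1$. Nor do we prove a new stability range, or treat $p=1$.
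\end{remark}

\subsection{Ideas behind the proof}
We use a cubical complex whose vertices are $m$-manifolds, whose edges are handle attachments, and whose higher cells are families of disjoint handles. It is a variant of the decompositions in \cite{MW} and \cite{Per17}. When all manifolds and all handles are allowed, Genauer's theorem \cite{Gen} formally implies that the complex fibres over a product of James constructions with fibre $Q(B_+)$. We then restrict the manifolds and the handles one index at a time, without changing this fibre. At the end the vertices are $p$-handlebodies and the edges are $(p+1)$-handles. The resolutions used in these steps are modeled on those of \cite{GRW17}.

Two further ideas replace general position. First, we never try to make a new cocore disjoint from an arbitrary finite set of old ones. We show instead that certain cubical diagrams of spaces of disks are highly cartesian, and apply the dual Blakers--Massey theorem. The estimates of Goodwillie and Klein \cite{GK} are too weak for this when the boundaries of the disks are fixed. In Section \ref{sec:disj} we show that letting the boundaries move improves them by exactly what is needed.

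Second, the last step requires the stable homology to be unchanged when a $p$-sphere in the boundary is marked. The same estimates show that the dependence on the marked spheres is polynomial. In Section \ref{sec:stable} we deduce that it is constant, by a geometric form of Scorichenko's argument in functor homology \cite{Sco}; see also \cite{Bet,Dja}.

\section{Complexes of Handles}

\subsection{Manifolds with Free Boundary}
Manifolds are smooth and compact, and corners are smoothed without comment. By \emph{equivalence} we mean weak homotopy equivalence, and by \emph{fibre} we mean homotopy fibre. Note that $m\ge2p+2\ge6$.

Fix $\theta:B\to BO(m)$, where $B$ is path-connected and receives a $p$-connected map from a finite complex. A $\theta$-structure on a manifold $Y$ of dimension $m$ or $d$ is a bundle map to $\theta^*\gamma^m$ from $TY$ or $TY\oplus\epsilon^1$ respectively. A $\theta$-embedding is an embedding together with a homotopy between the two $\theta$-structures on its source.

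Let $\cC$ be the cobordism category of $\theta$-manifolds with boundary, regarded as an $\infty$-category. Its objects are $d$-dimensional $\theta$-manifolds $P$. The space $\cC(P,P')$ is the moduli space of $m$-dimensional $\theta$-manifolds $W$ with $\partial W=P\cup\partial_fW\cup P'$. We call $\partial_fW$ the \emph{free boundary}. Genauer \cite{Gen} proved that
\begin{equation}\label{eq:genauer}
B\cC\simeq\Omega^{\infty-1}\Sigma^\infty B_+.
\end{equation}
Put $\cM(P)=\cC(P,\emptyset)$. Gluing on $W\in\cC(P,P')$ defines a map $\cM(P')\to\cM(P)$.

An element $N\in\cM(P)$ defines a path from $P$ to $\emptyset$ in $B\cC$. We close it up using the collar $P\times I\in\cC(\emptyset,P)$. This defines the \emph{scanning map} $\cM(P)\to Q(B_+)$. On a bundle with fibre $N$, it is the Becker--Gottlieb transfer followed by the structure map to $B$; see \cite{Gen,RS}.

\begin{defn}
We say that $N\in\cM(P)$ lies in $L_a$ if $N\to B$ is $a$-connected. We say that it lies in $U_b$ if $(N,\partial_fN)$ is $(m-b-1)$-connected. We let $\cH(P)\subset\cM(P)$ be the union of the components in $L_p\cap U_p$.
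\end{defn}

The condition $U_b$ holds if $N$ is built from $P\times I$ with handles of index at most $b$. We only use it for $b\ge p$.

Suppose that $\partial P$ has a basepoint. Give $S^p\times D^{q+1}$ the $\theta$-structure it inherits from a standard embedding in $D^m$. Gluing on $(P\times I)\natural(S^p\times D^{q+1})$, with the sum formed near the basepoint, defines a map $\sigma:\cH(P)\to\cH(P)$. Let $\cH_\infty(P)$ be its mapping telescope. Our main technical result is the following.

\begin{theorem}\label{thm:theta}
For every $\theta$-manifold $P$ with a basepoint in $\partial P$, the scanning map $\cH_\infty(P)\to Q(B_+)$ induces an isomorphism on integral homology.
\end{theorem}

Let $P\subset P'$ have codimension zero. The cylinder $P'\times I$ can be read as a morphism in either direction between $P$ and $P'$. Gluing it on defines maps
$$\ext:\cM(P)\to\cM(P'),\qquad\res:\cM(P')\to\cM(P).$$
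Up to homotopy, $\res$ just declares $P'\setminus P$ to be free. Its fibre over $N$ is the space of $\theta$-embeddings $P'\to\partial N$ which extend that of $P$.

\begin{lemma}\label{lem:conn}
Let $N'$ be obtained from $N\in\cM(P)$ by attaching a $j$-handle along $A\subset\partial_fN$. Let $P'$ be obtained from $P$ by attaching an $i$-handle.
\begin{enumerate}
\item[(a)] If $j\ge a$ and $N\in L_a$, then $N'\in L_a$. The converse holds if $j>a$.
\item[(b)] If $j\le b$ and $N\in U_b$, then $N'\in U_b$. The converse holds if $3\le j\le b+1$.
\item[(c)] If $j\ge3$, then $N'\in U_b$ if and only if $N$ lies in $U_b$ as an element of $\cM(P\sqcup A)$.
\item[(d)] The map $\ext$ preserves $U_b$, and reflects it if $i\ge3$. It preserves $L_a$ if $i\ge a$, and reflects it if $i>a$.
\item[(e)] The map $\res$ preserves and reflects $L_a$. It preserves $U_b$ if $i\le b$, and reflects it if $i<b$.
\end{enumerate}
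\end{lemma}

\begin{proof}
We use two facts. First, extending a $k$-connected map over cells of dimension at least $k$ gives a $k$-connected map, and the converse holds for cells of dimension greater than $k$. Second, $k$-connectivity is preserved by homotopy pushout, and is reflected by pushout along a $2$-connected map \cite[Proposition A]{Wall71}. The first fact gives all the claims about $L_a$.

Let $\partial^\circ$ be the closure of $\partial_fN\setminus A$. Then $\partial_fN$ is obtained from $\partial^\circ$ by attaching cells of dimension at least $m-j$, and $\partial_fN'$ by attaching cells of dimension at least $j$. Moreover $N'$ is obtained from $N\cup_{\partial^\circ}\partial_fN'$ by attaching an $m$-cell. This gives (b) and (c). Up to homotopy, $\ext$ attaches the same $i$-cell to a manifold and to its free boundary, while $\res$ attaches cells of dimension at least $d-i$ to the free boundary only. This gives (d) and (e).
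\end{proof}

\subsection{The Complex of Handles}
A \emph{$j$-handle in} $N\in\cM(P)$ is an embedding $D^j\times D^{m-j}\to N$ which meets $\partial N$ exactly in $D^j\times\partial D^{m-j}$, inside the interior of $\partial_fN$. Deleting it gives another element of $\cM(P)$. The free boundary of the latter contains the \emph{attaching region} $\partial D^j\times D^{m-j}$.

Let $\Lambda\subset\{0,\dots,m\}$, and let $\cV$ be a condition of the form $U_b$ or $L_a\cap U_b$. A \emph{configuration} consists of $N\in\cM(P)$ and, for each $j\in\Lambda$, a finite ordered list of $j$-handles in $N$, all of them pairwise disjoint. Its \emph{vertices} are the manifolds obtained by deleting some of these handles. We write $N_\bot$ for the result of deleting all of them, and $\partial^\circ\subset\partial_fN_\bot$ for the complement of the attaching regions. By Lemma \ref{lem:conn}(e),
\begin{equation}\label{eq:bottom}
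\text{if $\Lambda\subset[0,b]$ and $N_\bot\in U_b$, then $(N_\bot,\partial^\circ)$ is $(m-b-1)$-connected.}
\end{equation}

\begin{defn}
The space $X^\Lambda_\cV(P)$ consists of configurations with all vertices in $\cV$, together with a coordinate in $[0,1]$ for each handle. A handle is deleted when its coordinate is $0$. When its coordinate is $1$ it is forgotten, that is, it stays in $N$ but is struck from its list.
\end{defn}

More precisely, the moduli spaces of configurations form a semi-cubical space in each of the directions $j\in\Lambda$, and $X^\Lambda_\cV(P)$ is the realization. This realization is a homotopy colimit. For a strict model one takes $N$ to be a submanifold of $\mathbb R^\infty$ and fixes a way of smoothing the corners of a deleted handle.

Let $\Theta$ be the space of $\theta$-structures on $D^m$. The realization of the semi-cubical space $k\mapsto\Theta^k$ is the James construction $\cJ$ on $\Sigma\Theta_+$. Recording the $\theta$-structures on the handles gives a map $X^\Lambda_\cV(P)\to\cJ^\Lambda$, and we define
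$$\Phi^\Lambda_\cV(P)=\text{the fibre of }\;X^\Lambda_\cV(P)\to\cJ^\Lambda.$$
For $x\in\Theta^k$, let $A_x$ be the union of the attaching regions of $k$ handles with these $\theta$-structures. Their indices will be clear from the context. Deleting the handles identifies the moduli space of configurations over $x$, with no condition on the vertices, with $\cM(P\sqcup A_x)$.

\begin{lemma}\label{lem:homotopy}
Let $W'$ be obtained from $W\in\cC(P,P')$ by attaching a $j$-handle along the free boundary, where $j\in\Lambda$. If gluing on $W$ and gluing on $W'$ both preserve $\cV$, then they induce homotopic maps $X^\Lambda_\cV(P')\to X^\Lambda_\cV(P)$.
\end{lemma}

\begin{proof}
Glue on $W'$, put the new handle first in its list, and let its coordinate run from $0$ to $1$.
\end{proof}

Fix $j\in\Lambda$ and realize in all the other directions. This gives a semi-cubical space over $k\mapsto\Theta^k$, and we write $X_x$ for its fibre over $x\in\Theta^k$. Each entry of $x$ has two \emph{face maps} out of $X_x$, which delete or forget the corresponding handle.

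\begin{lemma}\label{lem:descent}
If all these face maps are equivalences, then $X^{\Lambda\setminus j}_\cV(P)\to X^\Lambda_\cV(P)\to\cJ$ is a fibre sequence. In that case $\Phi^{\Lambda\setminus j}_\cV(P)\to\Phi^\Lambda_\cV(P)$ is an equivalence. If the face maps are homology equivalences, then so is the map from $X^{\Lambda\setminus j}_\cV(P)$ to the fibre of $X^\Lambda_\cV(P)\to\cJ$. The same holds for mapping telescopes of such complexes over $\cJ$.
\end{lemma}

This is the usual descent property of homotopy colimits, together with its homological version from \cite{MS}; see also \cite{ERW}.

\subsection{Some Cubical Techniques}
We use the language of $k$-cartesian and $k$-cocartesian cubes, and the following facts from \cite[Section 1]{Go92}. Regard a map $Y\to Y'$ of $r$-cubes as an $(r+1)$-cube. It is $k$-cartesian if and only if the $r$-cube of fibres over each point of the initial vertex of $Y'$ is $k$-cartesian. If it and $Y'$ are $k$-cartesian, then so is $Y$. It is $k$-cartesian if $Y$ is $k$-cartesian and $Y'$ is $(k+1)$-cartesian. Finally, a composite of $k$-cartesian maps of cubes is $k$-cartesian.

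Suppose that for each $s\in\N$ we have a space of embeddings into a fixed manifold, possibly with extra structure. We call its points \emph{data with label $s$}. For a finite set $S\subset\N$, let $E(S)$ be the space of pairwise disjoint families of data labeled by $S$.

\begin{defn}\label{def:sep}
The data are \emph{separable} if the following two conditions hold.
\begin{enumerate}
\item[(S1)] There exist data with each label.
\item[(S2)] Let $r\ge1$, let $v_1,\dots,v_r$ be pairwise disjoint data with distinct labels, and let $s$ be a further label. Then the $r$-cube which sends $T\subset\{1,\dots,r\}$ to the space of data with label $s$ that avoid $\bigcup_{i\in T}v_i$ is $0$-cartesian.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:sep}
If the data are separable, then for each finite non-empty $T$ the cube $(E(S))_{S\subset T}$ is $(|T|-1)$-cocartesian. Hence $\hocolim_{S\ne\emptyset}E(S)$ is contractible. If in addition the spaces of data are connected and the cubes in \textup{(S2)} are $r$-cartesian, then the cube $(E(S))_{S\subset T}$ is $(\frac32|T|-1)$-cocartesian.
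\end{lemma}

\begin{proof}
View the $T$-cube as a map of cubes which forgets one label. Its cubes of fibres are those of (S2). Together with (S1) for $|T|=1$, this shows that it is $k(T)$-cartesian with $k(T)=0$. Under the additional hypotheses we can take $k(T)=\max(1,|T|-1)\ge|T|/2$. By the dual Blakers--Massey theorem \cite[Theorem 2.6]{Go92}, the $T$-cube is $k$-cocartesian, where $k$ is the minimum of $|T|-1+\sum_\alpha k(T_\alpha)$ over all partitions of $T$. Since $E(\emptyset)$ is a point, the claim about the homotopy colimit follows.
\end{proof}

Our main external input is multiple disjunction. Part (i) below is \cite[Theorem A]{GK}. Part (ii) is the main theorem of \cite{Go90}, in the form recalled in \cite{GK}. Part (iii) is due to Hudson \cite{Hud}.

\begin{theorem}\label{thm:GK}
Let $Y$ be an $n$-manifold. Let $C_1,\dots,C_r\subset Y$ be disjoint submanifolds with handle dimensions $c_i\le n-3$ relative to $\partial Y$, and put $C_S=\bigcup_{i\in S}C_i$. Let $R$ be a manifold with handle dimension $k\le n-3$ relative to a part of its boundary, and fix an embedding of that part in $\partial Y\setminus\bigcup_i C_i$. Put $\Sigma=\sum_i(n-c_i-2)$, and assume $r\geq 1$ in \textup{(i)} and \textup{(ii)}.
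\begin{enumerate}
\item[(i)] The cube $S\mapsto\Emb(R,Y\setminus C_S)$ is $(1-k+\Sigma)$-cartesian.
\item[(ii)] If $R$ is embedded in $Y\setminus\bigcup_iC_i$, then the cube of spaces of concordance embeddings of $R$ in $Y\setminus C_S$ is $(n-k-2+\Sigma)$-cartesian.
\item[(iii)] If $R$ is embedded in $Y$, then the space of concordance embeddings of $R$ in $Y$ is connected.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:low}
Let $Y$ and $R$ be $d$-dimensional $\theta$-manifolds. Suppose that $R$ has handle dimension $j\le p$ relative to a part $\partial_0R$ of its boundary which is $\theta$-embedded in $\partial Y$. Then every map $R\to Y$ over $B$ and relative to $\partial_0R$ is homotopic to a $\theta$-embedding. Moreover, $\theta$-embeddings of such manifolds satisfy \textup{(S2)}.
\end{lemma}

\begin{proof}
A map over $B$ is covered by an isomorphism of the once-stabilized tangent bundles. This can be destabilized, because $O(d)\to O(d+1)$ is $(d-1)$-connected. The Smale--Hirsch theorem then gives an immersion. Since $2j<d$, general position makes it an embedding on a neighborhood of the cores, into which we shrink $R$.

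For (S2), Theorem \ref{thm:GK}(i) applies, and $1-p+r(d-p-2)\ge0$. Adding the homotopy of $\theta$-structures, or passing to a union of components, pulls the cube back along a map to its terminal vertex. This does not affect the estimate.
\end{proof}

\section{Multiple Disjunction with Free Boundary}\label{sec:disj}
In this section $N$ is an $m$-manifold with $\partial N=P\cup\partial^\circ$, and $\partial^\circ$ plays the role of the free boundary. We fix $b\ge3$ and put $c=m-b\geq 0$.

A \emph{foot} is an embedded copy $Z\subset P$ of $D^b\times D^{c-1}$ which meets $\partial P$ in $D^b\times\partial D^{c-1}$. A \emph{tether} on $Z$ is an embedding $Z\times I\to N$ with two properties. It meets $P$ exactly in $Z\times\{0\}$, where it is the inclusion. It meets $\partial^\circ$ exactly in $D^b\times(\partial D^{c-1}\times I\cup D^{c-1}\times\{1\})$. Thus a tether is a thickened half-disk of dimension $c$, while a $b$-handle in $N$ is a thickened disk of dimension $c$. In general position arguments we work with these disks and half-disks and thicken them afterwards.

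Let $P_Z$ be obtained from $P$ by removing some disjoint feet. The moduli space of manifolds in $\cM(P)$ with disjoint tethers on these feet is equivalent to $\cM(P_Z)$, by cutting out the tethers. Under this equivalence, forgetting the tethers is the map $\ext$.

\begin{proposition}\label{prop:disj}
Suppose that $(N,\partial^\circ)$ is $(c-1)$-connected.
\begin{enumerate}
\item[(i)] Every foot admits a tether. There is a finite family of disjoint $b$-handles in $N$ such that $N$ is $c$-connected relative to the union of $\partial^\circ$ and these handles.
\item[(ii)] Let $r\ge1$, and let $v_1,\dots,v_r$ be pairwise disjoint finite families of $b$-handles or tethers. Put $v_S=\bigcup_{i\in S}v_i$. Let $E(S)$ be the space of disjoint families $\Delta$ in $N\setminus v_S$ which consist either of a fixed number of $b$-handles, or of tethers on fixed further feet. Then the cube $E$ is $0$-cartesian. It is $r$-cartesian if $c\ge3$ and only tethers are involved.
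\item[(iii)] If $c\ge3$ and $(N,\partial^\circ)$ is $c$-connected, then the space of tethers on a given foot is connected.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:conn}(c),(d), the hypothesis still holds after cutting out handles or tethers and passing to what remains of $\partial^\circ$.

Let $v$ be a possibly empty family of disjoint tethers. Since $c-1\le m-4$, Wall's theorem on geometrical connectivity \cite[Theorem 3]{Wall71} shows that $N\setminus v$ is built from a collar on $P\setminus v$ with handles of index at most $b$. Let $K$ be a thin regular neighborhood of the union of their descending disks. We call $K$ a \emph{spine for $v$}. It has handle dimension at most $b$ relative to $K\cap P$, and it avoids $v$ and $\partial^\circ$. Its complement is a product $P_1\times I$ with top $\partial^\circ$, in which the tethers of $v$ are vertical. Since $K\cap P$ thickens a complex of dimension at most $b-1$, we may assume that it avoids any given further feet.

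For (i), take $v$ to be empty. The vertical tethers and the $b$-handles of the decomposition are as required.

We turn to (ii). Restriction to $\Delta\cap\partial^\circ$ gives a fibration $E(S)\to E^\partial(S)$, whose fibres are spaces of embeddings with fixed boundary. By Theorem \ref{thm:GK}(i), the cube $E^\partial$ is $(2-c+r(b-2))$-cartesian and the cubes of fibres are $(1-c+r(b-2))$-cartesian. If $c\le2$ both numbers are non-negative and we are done. From now on $c\ge3$. In Steps 1 to 3 we assume that only tethers are involved.

\smallskip\noindent
\emph{Step 1: the total fibre of $E$ at any $\Delta_0\in E(\{1,\dots,r\})$ is $(r-1)$-connected.}
Choose a spine $K$ for $\Delta_0\cup v_1\cup\dots\cup v_r$. Let $E_K(S)\subset E(S)$ consist of the families which avoid $K$. Then $E_K$ is equivalent to a cube of spaces of concordance embeddings in $P_1$. By Theorem \ref{thm:GK}(ii) it is $(r+1)(b-2)$-cartesian, so its total fibre is $r$-connected.

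Now consider the $(r+1)$-cube $E_K\to E$. Since $K$ avoids $\partial^\circ$, this cube maps to the identity map of $E^\partial$, which is a cartesian cube. Apply Theorem \ref{thm:GK}(i) to the cubes of fibres, with $K$ as an additional submanifold. This is allowed because $b\le m-3$. We find that $E_K\to E$ is $k$-cartesian for
$$k=1-c+r(b-2)+(m-b-2)=r(b-2)-1\ge r-1.$$
So the map on total fibres is $(r-1)$-connected, which proves the claim.

\smallskip\noindent
\emph{Step 2: every $\Delta$ is isotopic to a family which avoids $v_1$.}
Choose a spine $K$ for $v_1$ which avoids the feet of $\Delta$. By general position, $\Delta$ meets $K$ in finitely many cocores of $b$-handles of $K$. Join each of these cocores to the foot of its tether by an arc in $\Delta$. Since $b\geq 3$, we may assume that the arcs are disjoint and avoid $v_1$.

The complement of $K\cup v_1$ is a product. So each arc, pushed off $\Delta$, bounds a $2$-dimensional half-disk there together with an arc in the bottom of the product. Since $2+c<m$, we can take these half-disks to be embedded, mutually disjoint and disjoint from $\Delta$. Enlarge $K$ to $K'$ by adding $1$-handles along the arcs and cancelling $2$-handles along the half-disks. The complement of $K'$ is again a product in which $v_1$ is vertical. The part of $\Delta$ outside $K'$ is now a family of tethers in this product, on feet which are disjoint from those of $v_1$. By Theorem \ref{thm:GK}(iii) it is isotopic to the vertical family, and that family avoids $v_1$.

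\smallskip\noindent
\emph{Step 3: the cube $E$ is $r$-cartesian.}
By Step 1 it suffices to show that it is $0$-cartesian. For $r=1$ this is Step 2. For $r\ge2$, write $E$ as a map of two $(r-1)$-cubes, which are formed in $N\setminus v_r$ and in $N$. By induction both are $1$-cartesian, so $E$ is $0$-cartesian.

\smallskip\noindent
\emph{Step 4: the case of handles.}
Suppose that $\Delta$ consists of handles. Record the position in $\partial^\circ\setminus v_S$ of a small disk in the boundary of each of them. The resulting cube of spaces of disks is $0$-cartesian by Theorem \ref{thm:GK}(i). Removing half-balls on these disks from $N$ identifies the fibres with spaces of tethers. So we may assume that $\Delta$ consists of tethers.

Suppose that $v_i$ consists of handles. Remove it in two stages: first a small half-ball at a boundary point of each handle, and then the remaining tethers. This writes $E$ as a composite of cubes. One of them involves only tethers, and is covered by Step 3. Each of the others has a direction in which only half-balls are removed. For such a cube, the fibres over $E^\partial$ are constant in that direction. The cube $E^\partial$ is at least $(1-(c-1)+(d-2))$-cartesian by Theorem \ref{thm:GK}(i), and this number is $b-1$. So all these cubes are $0$-cartesian, and (ii) is proved.

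\smallskip
For (iii), let $\Delta_0$ and $\Delta_1$ be tethers on the same foot. We may assume that $N$ is connected, with fundamental group $\pi$. Choose a spine $K$ for $\Delta_0$. The intersections of $\Delta_1$ with the cores of the $b$-handles define a cocycle in $C^b(N,P;\Z\pi)$. It is a coboundary, because $H^b(N,P;\Z\pi)\cong H_c(N,\partial^\circ;\Z\pi)=0$. Finger moves of $\Delta_1$ across the cores of the $(b-1)$-handles therefore make it zero. Since $b,c\ge3$, the Whitney trick now moves $\Delta_1$ off $K$. By Theorem \ref{thm:GK}(iii), it is then isotopic to the vertical tether $\Delta_0$.
\end{proof}

\section{The Homotopy Type of the Complexes of Handles}
In this section $\partial P$ has a basepoint, except in Proposition \ref{prop:all} where $P$ is arbitrary. The goal is the following theorem.

\begin{theorem}\label{thm:fibre}
The map $\Phi^{\{p+1\}}_{L_p\cap U_p}(P)\to\Phi^{[0,m]}_{U_m}(P)$ is an equivalence. Its target is equivalent to the space of paths from $P$ to $\emptyset$ in $B\cC$.
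\end{theorem}

\subsection{All Handles}
The condition $U_m$ is vacuous.

\begin{proposition}\label{prop:all}
There is an equivalence between $\Phi^{[0,m]}_{U_m}(P)$ and the space of paths from $P$ to $\emptyset$ in $B\cC$. It is natural in $P\in\cC$, and it extends the tautological map on $\cM(P)$.
\end{proposition}

\begin{proof}
Put $X(P)=X^{[0,m]}_{U_m}(P)$, which is a contravariant functor on $\cC$. Every $W\in\cC(P,P')$ is obtained from the disjoint union of collars on $P$ and $P'$ by attaching handles along the free boundary. By Lemma \ref{lem:homotopy}, all morphisms from $P$ to $P'$ therefore induce homotopic maps. There are morphisms in both directions between any two objects, and their composites induce maps homotopic to the identity. So $X$ inverts all morphisms, and there is a fibre sequence
$$X(P)\longrightarrow\hocolim_{\cC^{op}}X\longrightarrow B\cC.$$
The configurations over a point $x\in\Theta^k$ form the functor $P\mapsto\cM(P\sqcup A_x)$. This functor is represented by $A_x$ with the opposite normal direction, so its homotopy colimit is contractible. Hence $\hocolim X\to\cJ^{[0,m]}$ is an equivalence. The basepoint of $\cJ^{[0,m]}$ corresponds to the functor $\cM=\cC(-,\emptyset)$, and so maps to $\emptyset\in B\cC$. Taking the fibre of $X(P)\to\cJ^{[0,m]}$ gives the result.
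\end{proof}

\subsection{Restricting the Vertices}

\begin{proposition}\label{prop:vertices}
The following inclusions are equivalences.
\begin{enumerate}
\item $X^{[0,b]}_{U_{b-1}}(P)\subset X^{[0,b]}_{U_b}(P)$, for $p+2\le b\le m$.
\item $X^{[a+1,p+1]}_{L_{a+1}\cap U_{p+1}}(P)\subset X^{[a+1,p+1]}_{L_a\cap U_{p+1}}(P)$, for $0\le a<p$.
\item $X^{\{p+1\}}_{L_p\cap U_p}(P)\subset X^{\{p+1\}}_{L_p\cap U_{p+1}}(P)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $X'\subset X$ for the inclusion. We first define the \emph{systems} of a configuration in $X$.

In cases (1) and (3), with $b=p+1$ in case (3), a system is a finite list of disjoint $b$-handles in $N_\bot$ which avoid the attaching regions. We require $N_\bot$ to be $(m-b)$-connected relative to the union of $\partial^\circ$ and these handles. The cell decompositions in the proof of Lemma \ref{lem:conn} show that a system remains one for each face of the configuration. They also show that deleting it from any vertex gives a manifold in $U_{b-1}$. Deleting further $b$-handles preserves each of $U_b$, $U_{b-1}$ and $L_p$. Systems are separable, by \eqref{eq:bottom} and Proposition \ref{prop:disj}(i),(ii).

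In case (2), a system is a finite list of $(a+1)$-handles with $\theta$-structures, together with disjoint $\theta$-embeddings of their attaching regions in $\partial^\circ$. We require that attaching them puts $N_\bot$ in $L_{a+1}$. Then attaching them, along with any further $(a+1)$-handles, puts every vertex in $L_{a+1}\cap U_{p+1}$. By our hypothesis on $B$, attaching finitely many $(a+1)$-cells makes $N_\bot\to B$ an $(a+1)$-connected map \cite{Wall65}. Their attaching maps lift to $\partial^\circ$ by \eqref{eq:bottom}, as $m-p-2\ge p$. So systems are separable by Lemma \ref{lem:low}.

In each case let $X(S)$ be defined like $X$, using configurations equipped with disjoint systems labeled by $S$. Put $\widetilde X=\hocolim_{S\ne\emptyset}X(S)$, and let $\widetilde X'\subset\widetilde X$ be the part over $X'$. By Lemma \ref{lem:sep}, the projection $(\widetilde X,\widetilde X')\to(X,X')$ is an equivalence of pairs.

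A point of $\widetilde X$ consists of a point of $X$, systems $\Delta_s$ for $s\in S$, and barycentric coordinates $u_s$. Put $w_s=u_s/\max_t u_t$. For $\lambda\in[0,1]$, append the handles of the $\Delta_s$ to the configuration, in order of increasing $s$. Give those of $\Delta_s$ the coordinate $1-\lambda w_s$ in cases (1) and (3), and the coordinate $\lambda w_s$ in case (2). This respects the identifications at $u_s=0$, and defines a homotopy of maps of pairs $(\widetilde X,\widetilde X')\to(X,X')$. At $\lambda=0$ it is the projection. At $\lambda=1$ some system has been completely deleted or attached, so the image lies in $X'$. Hence all relative homotopy groups of $(X,X')$ vanish.
\end{proof}

\subsection{Restricting the Edges}
A $j$-handle attached to $P$ is called \emph{trivial} if, up to diffeomorphism, the result is obtained as follows. Attach $I^{j+1}\times D^{d-j-1}$ to $\partial P$ along one face, with a $\theta$-structure extending that of $P$. Then remove the product of $D^{d-j-1}$ with a small open cube in $I^{j+1}$. Filling this hole in again attaches a $(j+1)$-handle and gives back $P$ up to isotopy.

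\begin{proposition}\label{prop:high}
For $p+1\le b<m$, the map $\Phi^{[0,b]}_{U_b}(P)\to\Phi^{[0,b+1]}_{U_b}(P)$ is an equivalence.
\end{proposition}

\begin{proof}
Put $\cF=X^{[0,b]}_{U_b}$. We first show that $\ext:\cF(P)\to\cF(P')$ is an equivalence for every $\theta$-manifold $P$, whenever $P'$ is obtained from $P$ by attaching a handle of index $i\le b$.

Suppose that $i<b$. The map $\res\circ\ext$ glues on $P\times I$ with an $i$-handle attached. The map $\ext\circ\res$ glues on $P'\times I\cup_PP'\times I$, which becomes a cylinder on $P'$ after attaching an $(i+1)$-handle. By Lemma \ref{lem:homotopy}, both are homotopic to the identity.

Suppose that $i=b$. Choose disjoint parallel thickened cocores $Z_s\subset P'$ of the handle, for $s\in\N$. These are feet. Let $P_S=P'\setminus\bigcup_{s\in S}Z_s$. By Lemma \ref{lem:conn}(d), the space $\cF(P_S)$ is equivalent to the space of points of $\cF(P')$ equipped with disjoint tethers in $(N_\bot,\partial^\circ)$ on the feet $Z_s$, $s\in S$. Tethers are separable by \eqref{eq:bottom} and Proposition \ref{prop:disj}. So
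$$\hocolim_{S\ne\emptyset}\cF(P_S)\longrightarrow\cF(P')$$
is an equivalence. For $S\ne\emptyset$ and $s\notin S$, the manifold $P_{S\cup s}$ is obtained from a copy of $P_S$ by attaching a trivial $(b-1)$-handle, and the inclusion $P_{S\cup s}\subset P_S$ fills in its hole. By the case $i=b-1$, all the maps in the diagram are equivalences. The indexing poset is contractible, so $\cF(P)\simeq\cF(P_{\{s\}})\to\cF(P')$ is an equivalence.

Now we apply Lemma \ref{lem:descent} with $j=b+1$. By Lemma \ref{lem:conn}(b),(c), we have $X_x\simeq\cF(P\sqcup A_x)$. The face maps thus have the form $\cF(P''\sqcup A)\to\cF(P'')$, with $A=S^b\times D^{d-b}$. Precompose them with the equivalence $\ext:\cF(P'')\to\cF(P''\sqcup A)$. The composites take the disjoint union with $A\times I$ or with $D^m$. These manifolds are built from handles of index $0$ and $b$, so both composites are homotopic to the identity by Lemma \ref{lem:homotopy}. Hence the face maps are equivalences.
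\end{proof}

We call a handle of positive index attached to $P$ \emph{based} if its attaching region meets the component of $\partial P$ which contains the basepoint. Attaching regions are always assumed to avoid the basepoint itself, and handles carry $\theta$-structures.

\begin{lemma}\label{lem:res}
Let $1\le j\le a\le p$ and put $\cF=X^{[a+1,p+1]}_{L_a\cap U_{p+1}}$. If $P'$ is obtained from $P$ by attaching a based $j$-handle, then $\res:\cF(P')\to\cF(P)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $(D_j)$ be this statement for all $P$, and let $(C_j)$ be the special case in which the handle is trivial. We prove $(C_a)$, and the implications $(C_j)\Rightarrow(D_j)\Rightarrow(C_{j-1})$, the second for $j\ge2$.

For a trivial $a$-handle, $\ext$ preserves $L_a\cap U_{p+1}$. The cobordisms which induce $\res\circ\ext$ and $\ext\circ\res$ both become cylinders after attaching an $(a+1)$-handle. So $(C_a)$ follows from Lemma \ref{lem:homotopy}.

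Filling in the hole of a trivial based $(j-1)$-handle attaches a based $j$-handle. Restricting along the two handles in turn is an equivalence. So $(D_j)$ implies $(C_{j-1})$.

Finally assume $(C_j)$, and let $h$ be a based $j$-handle. Choose disjoint parallel copies $h_s\subset h$, for $s\in\N$, and put $P_S=P\cup\bigcup_{s\in S}h_s$. By Lemma \ref{lem:conn}(e), the space $\cF(P_S)$ is equivalent to the space of points of $\cF(P)$ equipped with disjoint $\theta$-embeddings in $\partial^\circ$ of the $h_s$, $s\in S$, relative to their attaching regions. The map $\partial^\circ\to B$ is $a$-connected by \eqref{eq:bottom}, so these embeddings are separable by Lemma \ref{lem:low}. Hence
\begin{equation}\label{eq:resolution}
\hocolim_{S\ne\emptyset}\cF(P_S)\longrightarrow\cF(P)
\end{equation}
is an equivalence. For $S\ne\emptyset$, a further copy $h_s$ is a trivial based handle on $P_S$, since it is parallel to one which is already there. By $(C_j)$, all the maps in the diagram are equivalences. So $\cF(P\cup h)\simeq\cF(P_{\{s\}})\to\cF(P)$ is an equivalence.
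\end{proof}

\begin{proposition}\label{prop:lowedges}
For $0\le a\le p$, the map $\Phi^{[a+1,p+1]}_{L_a\cap U_{p+1}}(P)\to\Phi^{[a,p+1]}_{L_a\cap U_{p+1}}(P)$ is an equivalence.
\end{proposition}

\begin{proof}
Put $\cF=X^{[a+1,p+1]}_{L_a\cap U_{p+1}}$, and apply Lemma \ref{lem:descent} with $j=a$. By Lemma \ref{lem:conn}(a),(b),(e), we have $X_x\simeq\cF(P\sqcup A_x)$. The face maps have the form $\cF(P''\sqcup A)\to\cF(P'')$, where $A$ is the attaching region of an $a$-handle $h$. One of them is $\res$, and the other attaches $h$.

If $a=0$, then $A$ is empty and the first map is the identity. The second adds a disjoint disk. This disk can be joined to $P''\times I$ by a $1$-handle, so the second map is homotopic to the identity by Lemma \ref{lem:homotopy}.

If $a\ge1$, choose a $d$-disk $D\subset\partial h$ which is obtained from $A$ by attaching an $a$-handle. Then $P''\natural D\cong P''$ is obtained from $P''\sqcup A$ by attaching a based $1$-handle and then a based $a$-handle. By Lemma \ref{lem:res}, the map
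$$\cF(P'')\simeq\cF(P''\natural D)\xrightarrow{\ \res\ }\cF(P''\sqcup A)$$
is an equivalence. Its composite with the first face map is homotopic to the identity. Its composite with the second glues on $(P''\natural D)\times I\cup_Ah$. Attaching the $(a+1)$-handle $(D\setminus A)\times I$ turns this cobordism into a cylinder, so this composite is homotopic to the identity too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibre}]
Start from $\Phi^{\{p+1\}}_{L_p\cap U_p}(P)$ and apply Proposition \ref{prop:vertices}(3). Then alternate Propositions \ref{prop:lowedges} and \ref{prop:vertices}(2), lowering $a$ from $p$ to $0$. The condition $L_0$ holds for all non-empty manifolds, so we reach $\Phi^{[0,p+1]}_{U_{p+1}}(P)$. Next alternate Propositions \ref{prop:high} and \ref{prop:vertices}(1), raising $b$ to $m$. Finally apply Proposition \ref{prop:all}.
\end{proof}

\section{Invariance of the Stable Homology}\label{sec:stable}
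It remains to remove the edges of index $p+1$. There are no other edges left to provide homotopies, so we now work in stable homology. The map $\sigma$ is supported near the basepoint, so it commutes with all the maps in this section. It acts invertibly on $H_*(\cH_\infty(P))$. Its homotopy class does not change if the sum is formed elsewhere on the based component of $\partial P$.

\subsection{Handles of Index $p$}

\begin{proposition}\label{prop:p}
Let $P'$ be obtained from $P$ by attaching a trivial based $p$-handle. Then $\ext:\cH_\infty(P)\to\cH_\infty(P')$ and $\res:\cH_\infty(P')\to\cH_\infty(P)$ are homology equivalences.
\end{proposition}

\begin{proof}
Both maps are defined by Lemma \ref{lem:conn}(d),(e), and $\res\circ\ext\simeq\sigma$. So it suffices to treat $\ext$.

Let $D=I^{p+1}\times D^{q-1}$ be the disk attached to $P$ in the definition of a trivial handle. We may take its $\theta$-structure to be constant in the standard framing. For a finite set $S$, choose disjoint small open cubes in $I^{p+1}$ indexed by $S$, and call them \emph{holes}. Let $P_S$ be obtained from $P\cup D$ by removing their products with $D^{q-1}$. Fix $k$ and put
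$$F(S)=H_k(\cH_\infty(P_S);\Z).$$

A partially defined map $f:T\to S$ determines a $\theta$-embedding $P_S\to P_T$. To construct it, compress $D$ towards $P$. Arrange that the hole $s$ contains exactly the holes in $f^{-1}(s)$, and that the holes where $f$ is undefined lie beyond the image. Configuration spaces of $I^{p+1}$ are simply connected, so the choices do not matter up to isotopy. The manifold $P_T$ is obtained from the image by attaching handles of index $p$ and $p+1$. So $\ext$ defines a map $f^*:F(S)\to F(T)$, and this makes $F$ a contravariant functor on finite sets and partial maps.

For $u\in T$, let $\varepsilon_u:F(T)\to F(T)$ be induced by the partial identity map which is undefined only at $u$. These are commuting idempotents. Put $\mathrm{cr}(T)=\bigcap_{u\in T}\ker\varepsilon_u$. The simultaneous eigenspaces give a decomposition
\begin{equation}\label{eq:cr}
F(T)\cong\bigoplus_{T_0\subset T}\mathrm{cr}(T_0),
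\end{equation}
where $\varepsilon_u$ acts on the summand $T_0$ by $0$ if $u\in T_0$, and by $1$ otherwise. We will show that $\mathrm{cr}(T)=0$ for all $T\ne\emptyset$. The case $|T|=1$ is the proposition.

\smallskip\noindent
\emph{Step 1: $\mathrm{cr}(T)=0$ for $|T|\ge2k+2$.}
Consider the cube $(\cH(P_S))_{S\subset T}$ whose maps fill in holes. By Lemma \ref{lem:conn}(d), the fibre of $\cH(P_S)\to\cH(P_\emptyset)$ over $N$ is the space of disjoint tethers in $N$ on the holes in $S$. Here $b=p+1\ge3$ and $c=q\ge3$, and $(N,\partial_fN)$ is $c$-connected. By Proposition \ref{prop:disj} and Lemma \ref{lem:sep}, the cube of fibres is $(\frac32|T|-1)$-cocartesian. So the same holds for the cube $(\cH_\infty(P_S))_{S\subset T}$. The homology of this last cube splits as in \eqref{eq:cr}. Hence $\mathrm{cr}(T)$ is the reduced homology of its total cofibre in degree $k+|T|$, which proves the claim.

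\smallskip\noindent
\emph{Step 2: three relations.}
Let $T'$ be a second copy of $T$, and put $Y=T\sqcup T'$. Let $\nabla:Y\to T$ be the fold map, and let $\alpha$ and $\beta$ be the partial maps obtained by restricting it to $T$ and to $T'$. Let $\rho:F(Y)\to F(T)$ be induced by $\res$ along the embedding determined by $\alpha$. We claim that
\begin{equation}\label{eq:relations}
\rho\alpha^*=\sigma^{|T|},\qquad\rho\varepsilon_u=\varepsilon_u\rho\ \text{ for }u\in T,\qquad\rho\nabla^*=\rho\beta^*.
\end{equation}
Write $P_Y$ as the boundary connected sum of $P$ with one copy of $S^p\times D^q$ for each element of $Y$. The first relation is then an iterate of $\res\circ\ext\simeq\sigma$. The second holds because $\rho$ and $\varepsilon_u$ are supported on different summands.

For the third, let $\gamma$ be $\beta$ or $\nabla$. The map $\rho\gamma^*$ glues on $P_Y\times I$, with $P_T$ embedded in one end via $\alpha$ and in the other via $\gamma$. This cobordism contains the union $W$ of $P\times I$ with collars on the two copies of $P_T$. As a $\theta$-cobordism, $W$ does not depend on $\gamma$.

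Inside $D\times I$, both $W$ and $P_Y\times I$ are simply connected thickenings of wedges of $p$-spheres. Let $e_y$ be the class of the sphere around the hole $y\in Y$. The basis of the $p$th homology of the first thickening maps to the classes $e_u$, together with the classes $e_{u'}$ if $\gamma=\beta$, or the classes $e_u+e_{u'}$ if $\gamma=\nabla$. In both cases this is a basis. Since $p\le d-3$, the complement of $W$ is thus a simply connected $h$-cobordism of dimension $m\ge6$. So it is a product, and both cobordisms are $\theta$-diffeomorphic to $W$. This proves \eqref{eq:relations}.

\smallskip\noindent
\emph{Step 3: conclusion.}
Suppose that $\mathrm{cr}(T)\ne0$ for some $T\ne\emptyset$. By Step 1 we may choose $|T|$ to be maximal. Let $x\in\mathrm{cr}(T)$ and put $\Pi=\prod_{u\in T}(1-\varepsilon_u)$, acting on $F(T)$ or on $F(Y)$.

On $F(Y)$, the operator $\Pi$ projects onto the summands of \eqref{eq:cr} indexed by sets which contain $T$. By maximality only $T$ itself contributes, so $\varepsilon_{u'}\Pi=\Pi$ for all $u'\in T'$. Since $(\prod_{u'\in T'}\varepsilon_{u'})\nabla^*=\alpha^*$, we get
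$$\Pi\nabla^*x=\Pi\alpha^*x=\alpha^*\Pi x=\alpha^*x.$$
On the other hand $\Pi\beta^*x=0$, because $\varepsilon_u\beta^*=\beta^*$ for $u\in T$ and $T$ is non-empty. By \eqref{eq:relations},
$$\sigma^{|T|}x=\rho\alpha^*x=\rho\Pi\nabla^*x=\Pi\rho\nabla^*x=\Pi\rho\beta^*x=\rho\Pi\beta^*x=0.$$
Since $\sigma$ is invertible, $x=0$. This is a contradiction.
\end{proof}

\subsection{Handles of Lower Index}

\begin{proposition}\label{prop:lower}
Let $P'$ be obtained from $P$ by attaching a based $j$-handle, where $1\le j\le p$. Then $\res:\cH_\infty(P')\to\cH_\infty(P)$ is a homology equivalence.
\end{proposition}

\begin{proof}
We repeat the induction of Lemma \ref{lem:res}, with $\cF=\cH_\infty$ and with homology equivalences in place of equivalences. The statement $(C_p)$ is Proposition \ref{prop:p}. All that remains to be checked is that \eqref{eq:resolution} is a homology equivalence.

Fix $N\in\cH(P)$. Let $E_N(S)$ be the space of disjoint $\theta$-embeddings of the parallel handles $h_s$, $s\in S$, in $\partial_fN$. The map $\partial_fN\to B$ is $p$-connected, so these data are separable by Lemma \ref{lem:low}. The fibre of $\cH(P_S)\to\cH(P)$ is the union $E'_N(S)\subset E_N(S)$ of those components for which $N$ lies in $U_p$ relative to $P_S$. If $j<p$, then $E'_N=E_N$ by Lemma \ref{lem:conn}(e), and we are done as before.

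Let $j=p$. Relative to $P_S$, the manifold $N$ always lies in $U_{p+1}$, so it is $2$-connected relative to its free boundary. By the Hurewicz theorem and duality, it lies in $U_p$ if and only if $H^{p+1}(N,P_S;G)=0$ for all local systems $G$ on $N$. Since $H^{p+1}(N,P;G)=0$, this says that
\begin{equation}\label{eq:unimodular}
H^p(N,P;G)\longrightarrow H^p(P_S,P;G)\quad\text{is surjective for all }G.
\end{equation}

Fix $n$ and $r$. For $S\subset\{1,\dots,n+r\}$, let $E''(S)\subset E_N(S)$ consist of the embeddings whose restriction to the labels at most $n$ lies in $E'_N$. Fix the embeddings with labels at most $n$. Their complement in $\partial_fN$ is still $p$-connected over $B$, because $d-p-1\ge p$. So the data with the last $r$ labels are separable in this complement. By Lemma \ref{lem:sep}, all faces of $E''$ in the last $r$ directions are $(r-1)$-cocartesian. Hence $\hocolim_{S\ne\emptyset}E''(S)$ has no reduced homology in degrees below $r-1$.

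The map $\sigma^r$ extends an embedding of $h_s$ along a cylinder in the free boundary of the cobordism which is glued on. For $1\le i\le r$, modify the cylinder with label $n+i$ by tubing it to the $i$th new sphere $S^p$, with its standard framing. This is possible because $h$ is based. The $\theta$-structure is unchanged up to homotopy, because the one on the new sphere extends over a disk. The new spheres contribute $r$ split summands to $H^p(\sigma^rN,P;G)$. The $i$th of them maps isomorphically onto the factor of $h_{n+i}$, and trivially to the other factors. So the modified embeddings satisfy \eqref{eq:unimodular}, and we obtain a natural map $E''(S)\to E'_{\sigma^rN}(S)$.

It follows that the stabilization map
$$\hocolim_{\emptyset\ne S\subset\{1,\dots,n\}}E'_N(S)\longrightarrow\hocolim_{\emptyset\ne S\subset\N}E'_{\sigma^rN}(S)$$
factors through $\hocolim_{S\neq\emptyset} E''(S)$. Since $n$ and $r$ are arbitrary, the fibres of \eqref{eq:resolution} are acyclic.
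\end{proof}

\section{The Stable Homology}

\subsection{Proof of Theorem \ref{thm:theta}}
Put $X=X^{\{p+1\}}_{L_p\cap U_p}(P)$. The map $\sigma$ acts on $X$ over $\cJ$, and we let $X_\infty$ be its mapping telescope. By Theorem \ref{thm:fibre}, the fibre of $X\to\cJ$ is the space of paths from $P$ to $\emptyset$ in $B\cC$. The map $\sigma$ acts on this space by concatenation with a loop, which is an equivalence. So by \eqref{eq:genauer} the fibre of $X_\infty\to\cJ$ is $Q(B_+)$. By Proposition \ref{prop:all}, the map from $\cH_\infty(P)$ to this fibre is the scanning map.

We apply the homological part of Lemma \ref{lem:descent}. By Lemma \ref{lem:conn}(a),(b),(c), the fibre over $x\in\Theta^k$ is $\cH_\infty(P\sqcup A_x)$. The face maps have the form $\cH_\infty(P''\sqcup A)\to\cH_\infty(P'')$, where $A=S^p\times D^q$ is the attaching region of a $(p+1)$-handle $h$.

Join $A$ to $P''$ by a based $1$-handle. The $\theta$-structure on $A$ extends over $h$, so the result $P''\natural A$ is $P''$ with a trivial based $p$-handle attached. By Propositions \ref{prop:p} and \ref{prop:lower}, the composite
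$$\cH_\infty(P'')\xrightarrow{\ \ext\ }\cH_\infty(P''\natural A)\xrightarrow{\ \res\ }\cH_\infty(P''\sqcup A)$$
is a homology equivalence. Following it by the face map which deletes $h$ gives $\sigma$. Following it by the face map which keeps $h$ gives the identity, because the two handles cancel. So both face maps are homology equivalences, and the theorem follows. \qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:pseudo}}
Take $B=B_M$ and $P=M$. Then $N_g=\sigma^g(M\times I)$ lies in $\cH(M)$. The fibre of $B_M\to BO(m)$ has no homotopy groups in degrees at least $p$, and $(N_g,M)$ has only $p$-cells. So the space of $\theta$-structures on $N_g$ relative to $M$ is contractible, and the component of $N_g$ in $\cH(M)$ is $\BDiff(N_g,M)$. Thus $\hocolim_g\BDiff(N_g,M)$ is a path component of $\cH_\infty(M)$. Theorem \ref{thm:main} now follows from Theorem \ref{thm:theta}, after translating the target to its basepoint component.

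For Theorem \ref{thm:pseudo}, note that $BC(M)\simeq\BDiff(N_0,M)$. Restricting diffeomorphisms to the free boundary commutes with stabilization. So the map in question factors as
$$BC(M)\longrightarrow\hocolim_g\BDiff(N_g,M)\longrightarrow\hocolim_g\BDiff^\partial(M_g).$$
The universal $N_0$-bundle over $BC(M)$ contains the trivial $M$-bundle as a fibrewise deformation retract. On this subbundle the structure map to $B_M$ is constant in the base. The Becker--Gottlieb transfer depends only on the fibre homotopy type \cite{BG}. Hence the scanning map $BC(M)\to Q_0((B_M)_+)$ is null-homotopic. By Theorem \ref{thm:main}, the first of the two maps above is therefore zero on reduced integral homology. \qed

\end{document}
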